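\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Approach to Equilibrium from Every Initial State]{Quantum Spin Systems That Approach Equilibrium from Every Initial State}
\author{Claude}
\date{Autonomous unpublished manuscript}

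\begin{document}

\begin{abstract}
In every dimension we construct a translation invariant spin $1/2$ Hamiltonian, with interactions decaying faster than any exponential, under which every state approaches the set of mixtures of KMS states outside a set of times of density zero. The initial state is arbitrary, and no average over space or time is applied to it. In particular, all stationary states, whether translation invariant or not, are mixtures of KMS states. In dimension one they are the mixtures of a single continuous family indexed by the temperature.

We deduce that all finite volume eigenstates are locally close to thermal mixtures at every bulk site, and that every extremal KMS state at finite inverse temperature has the property of return to equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of the main results.}
Thermodynamics rests on the expectation that a large isolated system, however it is prepared, will look locally thermal at almost all late times. The purpose of this paper is to show that there are short range quantum spin systems for which this is literally true.

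Let $\cA$ be the quasi-local algebra of spins $1/2$ on $\Z^d$, with local subalgebras $\cA_\Lambda$ and translations $\tau_x$. Put $B_r=\{-r,\dots,r\}^d$ and let $\pi_r\colon\cA\to\cA_{B_r}$ be the normalized partial trace. We write $\cA_\infty$ for the Fr\'echet space of observables for which all the norms
\[
\|A\|_\kappa=\|A\|+\sup_{r\ge0}e^{\kappa r}\|A-\pi_rA\|,\qquad \kappa=1,2,\dots,
\]
are finite, and $\cH$ for its self-adjoint part. An energy density $h\in\cH$ defines the formal Hamiltonian $\sum_x\tau_xh$ and a time evolution $\alpha^h_t$ of $\cA$.

For $\beta\in[-\infty,\infty]$ let $K_\beta(h)$ be the set of KMS states of $\alpha^h$ at inverse temperature $\beta$. As usual, $\beta=\pm\infty$ corresponds to ground and ceiling states. Let $\cG(h)$ be the closed convex hull of $\bigcup_\beta K_\beta(h)$. We metrize the weak$^*$ topology on states by
\[
\dist(\omega,\omega')=\sum_{i\ge1}2^{-i}|\omega(O_i)-\omega'(O_i)|,
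\]
where $(O_i)$ is dense in the unit ball of $\cA$.

\begin{theorem}\label{thm:main}
For every $d\ge1$ there exists $h\in\cH$ such that $\alpha^h$ is nontrivial and
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\ \sup_\omega\ \frac1T\int_0^T\dist\bigl(\omega\circ\alpha^h_t,\,\cG(h)\bigr)\,dt=0,
\end{equation}
where the supremum runs over all states of $\cA$.
\end{theorem}

For chains the limiting set can be described completely.

\begin{theorem}\label{thm:chain}
If $d=1$, then $h$ in Theorem \ref{thm:main} can be chosen so that $K_\beta(h)$ consists of a single state $\omega_\beta$ for every $\beta\in[-\infty,\infty]$. The map $\beta\mapsto\omega_\beta$ is continuous, and $\cG(h)$ is the set of integrals $\int\omega_\beta\,dm(\beta)$ against probability measures $m$.
\end{theorem}

In the following three corollaries $h$ is given by Theorem \ref{thm:main}. The first is the ergodic hypothesis with no assumption of spatial homogeneity.

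\begin{corollary}\label{cor:stationary}
The set of stationary states of $\alpha^h$ equals $\cG(h)$, and every state that is periodic in time is stationary. In particular, all limit points of the time averages of any state belong to $\cG(h)$.
\end{corollary}

Thus the system has no nonequilibrium steady states, even when it is started with two half-spaces at different temperatures. The next statement concerns finite systems. Let $H_\Lambda$ be the Hamiltonian of a finite set $\Lambda$, defined in \S\ref{ss:dynamics}.

\begin{corollary}\label{cor:eigen}
For each $\eta>0$ there is $r$ with the following property. Let $\Lambda\supset B_r$ be finite and let $W\in\cA_{\Lambda\setminus B_r}$ be self-adjoint. If the restriction of a state $\omega$ to $\cA_\Lambda$ is given by an eigenvector of $H_\Lambda+W$, then $\dist(\omega,\cG(h))<\eta$.
\end{corollary}

By translation invariance this applies around every site far from the boundary. There are neither exceptional eigenvectors nor exceptional bulk sites. Finally, for a local disturbance of equilibrium we can identify the limit.

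\begin{corollary}\label{cor:return}
Let $\beta\in\R$, let $\omega$ be an extreme point of $K_\beta(h)$, and let $\varphi$ be a state that is normal in the GNS representation of $\omega$. Then $T^{-1}\int_0^T\dist(\varphi\circ\alpha_t^h,\omega)\,dt\to0$.
\end{corollary}

\begin{remark}
The set $\cG(h)$ in \eqref{eq:main} cannot be replaced by a smaller closed set, because its elements are stationary. Exceptional times must be allowed in any statement that is uniform in $\omega$, because $\alpha^h_t$ is invertible. On the other hand, our Hamiltonians are specially constructed. We do not obtain interactions of finite range or a rate in \eqref{eq:main}, and for a general initial state we do not determine which mixture of temperatures is seen at a given time.
\end{remark}

\subsection{Related results}

\subsubsection{The ergodic hypothesis for infinite systems}
In the theory of hydrodynamic limits one needs to know that regular translation invariant stationary states are mixtures of Gibbs states. For classical dynamics with added noise, statements of this type were proved by Olla, Varadhan and Yau \cite{OVY} and by Fritz, Funaki and Lebowitz \cite{FFL}. In the quantum derivation of the Euler equations by Nachtergaele and Yau \cite{NY} it is an assumption. Haag, Kastler and Trych-Pohlmeyer \cite{HKT} derived the KMS condition for a stationary state from hypotheses of stability and decay of correlations in time. We know of no earlier short range Hamiltonian with nontrivial dynamics for which all stationary states, with no condition of homogeneity or regularity, were shown to be thermal.

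\subsubsection{Approach to equilibrium and steady states}
The long time behavior of free fermions was described by Lanford and Robinson \cite{LR}, and that of Ising type interactions by Emch \cite{Em} and Radin \cite{Ra}. These systems have infinitely many conserved quantities, and their limit states need not be thermal. Jak\v si\'c, Pillet and Tauber \cite{JPT} posed the problem of finding when the time averages of translation invariant states converge to KMS states, and began a structural theory which is continued in \cite{JPS}. Inhomogeneous initial states appear in the problem of return to equilibrium, which goes back to Robinson \cite{Ro}, and in the theory of steady states. In the latter setting Ruelle \cite{Ru01} expected that coupled reservoirs of dimension less than three relax to an equilibrium state.

\subsubsection{Thermalization of finite systems}
Among recent results, Shiraishi \cite{Sh} proves thermalization of subsystems in a nearest neighbor chain for specified initial states, some of which are macroscopically nonuniform. Pilatowsky-Cameo, Styliaris, Bakshi and Malz \cite{PSBM} treat suitable ensembles of initial states on rings whose Hamiltonian has nondegenerate spectral gaps. These works allow strictly local interactions and restrict the initial state. Theorem \ref{thm:main} allows rapidly decaying tails and covers all states of the infinite system.

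\subsection{Comments on the proof}
We use the method of approximation by conjugation of Anosov and Katok \cite{AK}; see \cite{FH} for its use in producing uniquely ergodic maps. At each stage the dynamics is conjugate to that of a classical potential $g$. We add a very small classical term, conjugated by an automorphism that commutes with the dynamics of $g$. Because the state is arbitrary, we may not discard a set of sites of small density. This leads to three difficulties.

The first is that a classical Hamiltonian usually has localized stationary excitations over its ground state. If the ground state is frozen, a translation invariant conjugation cannot spread all of them out, since it maps a flat band to a flat band. We therefore use potentials whose extremal configurations can always be changed locally at no cost. This degeneracy is reduced at each stage, and in dimension one it disappears in the limit. In Section \ref{sec:flexible} we classify all microcanonical measures of these potentials. Related results on the equivalence of ensembles are in \cite{AGL,Ge,PS}.

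The second is that no translation invariant classical term forces stationary states to be diagonal. A defect in a periodic background, for example, can be in a superposition of positions. We show in Section \ref{sec:sparse} that one can force a weaker property: the entries of the reduced density matrix on any set $S$ have absolute sum polynomial in $|S|$. The counting behind this is adapted from the study of indistinguishable asymptotic pairs in \cite{BLS}.

The third is to thermalize all such states with one automorphism, which is done in Section \ref{sec:estimates}. Ising couplings to many distant spins destroy phases, as in \cite{Em,Ra}. Here they make matrix entries exponentially small, which beats the polynomial bound. By alternating these couplings with short energy conserving evolutions, we make an automorphism imitate a Markov process that resamples large blocks. We work with two copies of the system throughout, which is what removes the time average from the state in \eqref{eq:main}.

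\section{Background}

\subsection{Quasi-local dynamics}\label{ss:dynamics}
For $h\in\cH$ put $h^{(0)}=\pi_0h$ and $h^{(r)}=\pi_rh-\pi_{r-1}h$. The terms $\tau_xh^{(r)}$ form an interaction that decays faster than any exponential in $r$. Let $H_\Lambda$ be the sum of those terms for which $B_r+x\subset\Lambda$. For $A\in\cA_\infty$ set
\[
\delta_h(A)=i\sum_x[\tau_xh,A],\qquad\text{so that}\quad\|\delta_h(A)\|\le C_d\|h\|_1\|A\|_1 .
\]
We use the following standard consequence of the Lieb--Robinson bounds with exponential weights \cite[Sections 3 and 4]{NSY}. The maps $A\mapsto e^{itH_\Lambda}Ae^{-itH_\Lambda}$ converge strongly to a strongly continuous automorphism group $\alpha^h_t$. This group commutes with translations and preserves $\cA_\infty$, and its generator agrees with $\delta_h$ on $\cA_\infty$.

Being dense and invariant, $\cA_\infty$ is a core for the generator. The local observables are also a core, since $\|A-\pi_rA\|_1\to0$ for $A\in\cA_\infty$.

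\begin{lemma}\label{lem:dynamics}
(a) If an automorphism $V$ commutes with translations and $V\cA_\infty=\cA_\infty$, then $V\alpha^h_tV^{-1}=\alpha_t^{Vh}$.

(b) If the groups $\alpha^h$ and $\alpha^{h'}$ commute, then $\alpha^h_t\alpha^{h'}_t=\alpha_t^{h+h'}$.

(c) If $h_j\to h$ in $\cH$, then $\alpha^{h_j}_t(A)\to\alpha^h_t(A)$ for each $A\in\cA$, uniformly for bounded $t$.
\end{lemma}

\begin{proof}
In (a) and (b) the generators of the two sides agree on the core $\cA_\infty$. Part (c) is the Trotter--Kato theorem \cite[Section III.4]{EN}, as $\delta_{h_j}\to\delta_h$ on this core.
\end{proof}

\subsection{KMS states}\label{ss:kms}
For real $\beta$, a stationary state $\omega$ is in $K_\beta(h)$ if $\omega(B\alpha^h_{i\beta}(A))=\omega(AB)$ on a dense invariant $*$-algebra of entire elements. A state is in $K_{\pm\infty}(h)$ if $\mp i\,\omega(A^*\delta_h(A))\ge0$ for all local $A$. Each $K_\beta(h)$ is a nonempty compact convex set of stationary states. We need two further facts.

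\begin{enumerate}
\item[(K1)] If $h_j\to h$ in $\cH$, $\beta_j\to\beta$ in $[-\infty,\infty]$ and $\omega_j\in K_{\beta_j}(h_j)$, then every limit point of $(\omega_j)$ is in $K_\beta(h)$. This is \cite[Proposition 5.3.25]{BR} combined with Lemma \ref{lem:dynamics}(c).
\item[(K2)] If $d=1$, then $K_\beta(h)$ is a single point for all $h\in\cH$ and $\beta\in\R$, because the surface energies of intervals are bounded \cite{Ar}.
\end{enumerate}

Since $\dist$ comes from a norm, (K1) passes to convex hulls:
\begin{equation}\label{eq:usc}
h_j\to h\quad\Longrightarrow\quad\sup_{\omega\in\cG(h_j)}\dist(\omega,\cG(h))\to0 .
\end{equation}

\subsection{Classical observables}\label{ss:classical}
Let $X=\{0,1\}^{\Z^d}$ and $(T_x\sigma)_y=\sigma_{x+y}$. We identify $C(X)$ with the diagonal subalgebra of $\cA$, so that $\tau_xf=f\circ T_x$. Let $E\colon\cA\to C(X)$ be the map that keeps the diagonal entries. A probability measure $\mu$ on $X$ is identified with the state $\mu\circ E$. In particular, $\sigma\in X$ gives the product state $\omega_\sigma(A)=(EA)(\sigma)$.

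A \emph{pattern} on a finite set $\Lambda$ is an element $a\in\{0,1\}^\Lambda$. Its cylinder is denoted by $[a]$, and $e_{ab}=|a\rangle\langle b|$ are the matrix units of $\cA_\Lambda$. The union of patterns $a,u$ on disjoint sets is written $au$.

Let $g$ be a real function of $\sigma|_{B_R}$. We call the translates of $B_R$ \emph{windows}. If $\sigma'$ and $\sigma$ differ at finitely many sites, their energy difference is
\[
\Delta(\sigma',\sigma)=\sum_x\bigl(g(T_x\sigma')-g(T_x\sigma)\bigr).
\]
We write $\sigma'\sim\sigma$ if in addition $\Delta(\sigma',\sigma)=0$. A pair of patterns $(a,b)$ on $\Lambda$ is \emph{framed} if $\Lambda$ contains every window that meets the set where $a$ and $b$ differ. Then $\Delta(a,b)$ is well defined and
\begin{equation}\label{eq:eigen}
\alpha^g_t(e_{ab})=e^{it\Delta(a,b)}e_{ab}.
\end{equation}
The matrix units of framed pairs span the local observables.

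\subsection{Markov semigroups}\label{ss:markov}
Consider a jump process on $X$ with bounded rates, whose jumps have bounded diameter and whose rates depend only on the sites within a bounded distance of the jump. Its generator $L$, defined on local functions, has a closure that generates a Markov semigroup $e^{tL}$ on $C(X)$ \cite[Section I.3]{Li}. We also use Chernoff's product formula \cite[Section III.5]{EN}: if $F(s)$ are contractions with $F(0)=1$ and $s^{-1}(F(s)f-f)\to Lf$ on a core, then $F(T/N)^N\to e^{TL}$ strongly.

\section{Flexible potentials}\label{sec:flexible}

\subsection{Definition and local modifications}
Call a pattern \emph{low} if it contains at most one $1$, and \emph{high} if it contains at most one $0$.

\begin{definition}\label{def:flexible}
A \emph{flexible potential} of radius $R\ge1$ is a rational valued function $g$ of $\sigma|_{B_R}$ that attains its minimum exactly on the low patterns and its maximum exactly on the high patterns.
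\end{definition}

For $d=1$, the majority of $\sigma_{-1},\sigma_0,\sigma_1$ is an example. If $g$ and $k$ are flexible of radii $R\le n$ and $\eps>0$ is rational, then $g+\eps k$ is flexible of radius $n$, since restrictions of low patterns are low and restrictions of high patterns are high. Exchanging $0$ with $1$ and $g$ with $-g$ preserves the definition, so each statement below about low windows has a counterpart for high windows.

Throughout Sections \ref{sec:flexible}--\ref{sec:estimates} we fix a flexible $g$ of radius $R$ with values in $q^{-1}\Z$. Let $X^-$ be the set of configurations all of whose windows are low, and $X^+$ the set of those all of whose windows are high. Let $X^\infty$ consist of the configurations with infinitely many non-low windows and infinitely many non-high windows. To \emph{erase} a set means to put $0$ at all its sites. Erasing keeps low windows low.

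\begin{lemma}\label{lem:lower}
There is $\rho_0$ such that, if the window of $\sigma$ centered at $x$ is not low, then erasing $B_\rho+x$ strictly lowers the energy for some $\rho\le\rho_0$.
\end{lemma}

\begin{proof}
Take $x=0$, and let the nonzero values of $g-\min g$ lie in $[c,C]$, where $c>0$. Let $N(\rho)\ge1$ count the non-low windows centered in $B_\rho$. Erasing $B_{\rho+R}$ makes all these windows low and does not affect windows centered outside $B_{\rho+2R}$. So it changes the energy by at most
\[
-cN(\rho)+C\bigl(N(\rho+2R)-N(\rho)\bigr).
\]
If this is nonnegative for $\rho=0,2R,\dots,2R(m-1)$, then $(1+c/C)^m\le N(2Rm)\le(4Rm+1)^d$. This bounds $m$ independently of $\sigma$.
\end{proof}

\begin{lemma}\label{lem:compensate}
(a) If $\sigma\in X^\infty$, then every cylinder contains some $\sigma'\sim\sigma$.

(b) There is $n_0$ such that every $\sigma\in X$ admits $\sigma'\sim\sigma$, $\sigma'\ne\sigma$, which agrees with $\sigma$ outside $B_{n_0}$.
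\end{lemma}

\begin{proof}
(a) Let $\Gamma\subset q^{-1}\Z$ be the set of energy changes that can be produced by finite modifications of $\sigma$ arbitrarily far from the origin. It is closed under addition, since the effects of distant modifications add. By Lemma \ref{lem:lower}, its counterpart and the pigeonhole principle, $\Gamma$ has elements of both signs. Hence it is a group.

Modify $\sigma$ at finitely many sites to get $\sigma''$ in the given cylinder, and put $\gamma=\Delta(\sigma'',\sigma)$. Choose $\Lambda$ so that $(\sigma''|_\Lambda,\sigma|_\Lambda)$ is framed. Overwriting $\sigma$ on $\Lambda+x$ with a copy of $\sigma|_\Lambda$ changes the energy by some $\gamma_x$, while overwriting it with a copy of $\sigma''|_\Lambda$ changes it by $\gamma_x+\gamma$. As $\gamma_x$ takes finitely many values, it is constant along a sequence $x\to\infty$. Thus $\gamma$ is a difference of two elements of $\Gamma$, and $-\gamma\in\Gamma$. Applying to $\sigma''$ a distant modification with energy change $-\gamma$ gives $\sigma'$.

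(b) If $\sigma\in X^\infty$, part (a) gives some $\sigma'\sim\sigma$ different from $\sigma$. Otherwise we may assume that all distant windows are low. If $\sigma$ has infinitely many $1$'s, erase a distant one, and if not, insert a distant one. In each case the same modification works on a cylinder around $\sigma$, so compactness gives $n_0$.
\end{proof}

\subsection{Characterization of symmetric measures}
A \emph{move} is a framed pair $(a,b)$ with $\Delta(a,b)=0$. It defines an involution $\theta_{ab}$ of $X$, which exchanges the patterns $a$ and $b$ and fixes all configurations outside $[a]\cup[b]$. A probability measure $\mu$ is \emph{symmetric} if $\mu[a]=\mu[b]$ for every move. Let $\cM(g)$ be the compact convex set of symmetric measures. They are not assumed to be translation invariant.

If $(a,b)$ is a move, then so is $(au,bu)$. Hence a symmetric measure is invariant under each $\theta_{ab}$. Since there are countably many moves, the $\sim$-saturation of a null set is null.

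\begin{lemma}\label{lem:support}
Let $\mu\in\cM(g)$. Then either $\mu(X^-\cup X^+)=1$, or all cylinders have positive measure.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compensate}(a), the saturation of any cylinder contains $X^\infty$. So if some cylinder is null, then $\mu(X^\infty)=0$. By symmetry it remains to show that the configurations with a finite nonzero number of non-low windows form a null set.

Given such a configuration, choose a box $\Lambda_0$ containing its non-low windows, let $\Lambda=\Lambda_0+B_{2R}$, and erase $\Lambda\setminus\Lambda_0$. This does not change the energy. The result lies in a set
\[
Y=\{\sigma\in[a]:\text{every window not contained in }\Lambda_0\text{ is low}\},
\]
where the pattern $a$ on $\Lambda$ vanishes off $\Lambda_0$ and contains a non-low window. There are countably many such sets, so it is enough to prove that $\mu(Y)=0$.

Let $x$ be large. Starting from $\sigma\in Y$, erase $\Lambda$, then erase $\Lambda+x$, and then write a copy of $a$ on $\Lambda+x$. The first step leads into $X^-$, the second costs nothing, and the third restores exactly the energy removed in the first. We obtain a map from $Y$ into the translate $Y_x$ of $Y$ by $x$. Split $Y$ according to the pattern on $\Lambda+x$. On each part the map is injective and is piecewise given by moves, so it preserves measure. Therefore $\mu(Y_x)\ge2^{-|\Lambda|}\mu(Y)$. The sets $Y_x$ are disjoint, because the location of the non-low windows determines $x$. It follows that $\mu(Y)=0$.
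\end{proof}

\begin{proposition}\label{prop:ensembles}
(a) $\cM(g)\subset\cG(g)$.

(b) If $d=1$, then each of the sets $\cM(g)\cap K_{\pm\infty}(g)$ has at most one element.
\end{proposition}

\begin{proof}
(a) For local $A$ we have
\begin{equation}\label{eq:ground}
-i\,\omega_\sigma(A^*\delta_g(A))=\sum_{\sigma'}|\langle\sigma'|A|\sigma\rangle|^2\Delta(\sigma',\sigma).
\end{equation}
Thus measures on $X^-$ are ground states and measures on $X^+$ are ceiling states. By the Krein--Milman theorem and Lemma \ref{lem:support}, it suffices to treat an extreme point $\mu$ of $\cM(g)$ that charges all cylinders.

Conditioning on a tail event preserves symmetry, so $\mu$ is trivial on tail events. By backward martingale convergence, every cylinder is asymptotically independent of the events outside a large box, uniformly in these events. Choose $x_n\to\infty$ so that the law of $T_{x_n}\sigma$ under $\mu$ converges to a measure $\nu$. Then $\nu\in\cM(g)$.

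Let $(a,b)$ and $(a',b')$ be framed pairs with $\Delta(a,b)=\Delta(a',b')$. Place $a'$ and $b'$ at $x_n$. For large $n$ the pair $(ab',ba')$ is a move, and in the limit we get
\begin{equation}\label{eq:exchange}
\mu[a]\,\nu[b']=\mu[b]\,\nu[a'].
\end{equation}
We claim that $\nu$ charges all cylinders. If not, then $\nu(X^-\cup X^+)=1$, and we may assume that $\nu(X^-)>0$. Let $b$ be the zero pattern on a large box, and obtain $a$ from $b$ by inserting two adjacent $1$'s at the center. The saturation of $[b]$ contains $X^-$, so $\nu[b]>0$. Now \eqref{eq:exchange} with $(a',b')=(a,b)$ gives $\nu[a]>0$. This is impossible, since $[a]$ is disjoint from $X^-\cup X^+$.

It now follows from \eqref{eq:exchange} that $\mu[a]/\mu[b]=\chi(\Delta(a,b))$ for a positive function $\chi$. By juxtaposing and reversing framed pairs we see that the values of $\Delta$ form a subgroup of $q^{-1}\Z$. For framed pairs on disjoint sets, the identity
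\[
\frac{\mu[aa']}{\mu[bb']}=\frac{\mu[aa']}{\mu[ba']}\cdot\frac{\mu[ba']}{\mu[bb']}
\]
shows that $\chi$ is a homomorphism. So there is $\beta\in\R$ with $\mu[a]=e^{-\beta\Delta(a,b)}\mu[b]$ for all framed pairs. By \eqref{eq:eigen}, this is the KMS identity for $A=e_{ab}$ and $B=e_{ba}$. For any other matrix unit $B$ on the same set, both sides of that identity vanish. Hence $\mu\in K_\beta(g)$.

(b) Let $\mu\in\cM(g)$ be a ground state. Taking $A=e_{ab}$ in \eqref{eq:ground} gives $\mu[b]=0$ whenever $(a,b)$ is framed and $\Delta(a,b)<0$. By Lemma \ref{lem:lower}, $\mu(X^-)=1$. For $d=1$ the set $X^-$ is the mixing subshift of finite type in which the $1$'s are more than $2R$ apart. Given the configuration outside an interval, $\mu$ is uniform on the allowed fillings, so it is a Gibbs measure on $X^-$ for the zero potential. A mixing subshift of finite type has only one such measure \cite[Chapter 5]{Ru78}. Ceiling states are handled in the same way.
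\end{proof}

\section{Sparse states}\label{sec:sparse}

\begin{definition}
A state $\Omega$ of $\cA\otimes\cA$ is \emph{$n$-sparse} if for every nonempty $S\subset B_n$
\begin{equation}\label{eq:sparse}
\sum_{a_1,b_1,a_2,b_2\in\{0,1\}^S}|\Omega(e_{a_1b_1}\otimes e_{a_2b_2})|\le36|S|^4 .
\end{equation}
It is \emph{sparse} if it is $n$-sparse for all $n$.
\end{definition}

The $n$-sparse states form a decreasing sequence of compact sets.

\begin{lemma}\label{lem:sparse}
For each $n\ge R$ there are a flexible potential $k$ of radius $n$ and $\eps_0>0$ such that, for $0<\eps<\eps_0$, every state invariant under the group $\alpha_t^{g+\eps k}\otimes\alpha_t^{g+\eps k}$ is $n$-sparse.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_m$ be the patterns on $B_n$ that are neither low nor high, and fix an integer $M>4|B_{2n}|$. Let $k$ equal $0$ on low patterns, $M^i$ on $p_i$, and $M^{m+1}$ on high patterns.

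Suppose that two configurations are each modified inside $B_n$. Let $D_i$ be the total change in the number of occurrences of $p_i$, and $D_{m+1}$ that in the number of high windows. Then $|D_i|\le2|B_{2n}|<M/2$. The total change of energy for $g+\eps k$ is an element of $q^{-1}\Z$ plus $\eps\sum_iM^iD_i$. Choose $\eps_0$ so that the last term always has modulus less than $1/q$. Then the total change can vanish only if all the $D_i$ vanish.

Let $\Omega$ be invariant and $S\subset B_n$. Write $\mathbf a=(a_1,a_2)$ and $\mathbf b=(b_1,b_2)$ for pairs of patterns on $S$, and $\mathbf u=(u_1,u_2)$ for pairs of patterns on $B_{3n}\setminus S$. Put
\[
\rho_{\mathbf u}(\mathbf a,\mathbf b)=\Omega(e_{a_1u_1,\,b_1u_1}\otimes e_{a_2u_2,\,b_2u_2}).
\]
These matrices are positive semidefinite and their traces add up to $1$. If $\rho_{\mathbf u}(\mathbf a,\mathbf b)\ne0$, then \eqref{eq:eigen} and invariance imply that all $D_i$ vanish for the change from $\mathbf b$ to $\mathbf a$.

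Assume this, and suppose that $b_1$ is neither low nor high. Every extension of $b_1$ to $B_n$ is one of the $p_i$, so the change preserves the total number of occurrences of $b_1$. It can only affect occurrences at $S+v$ with $v\in S-S$. Before the change there is such an occurrence, with $v=0$. Hence $b_1$ occurs in $a_1u_1$ or in $a_2u_2$ at $S+v$ for some $v\in S-S$.

There are at most $2|S|+2$ low or high patterns on $S$. So, given $\mathbf a$ and $\mathbf u$, there are at most $2|S|^2+2|S|+2\le6|S|^2$ possibilities for $b_1$, and likewise for $b_2$. Each row and each column of $\rho_{\mathbf u}$ therefore has at most $36|S|^4$ nonzero entries. Summing
\[
|\rho_{\mathbf u}(\mathbf a,\mathbf b)|\le\tfrac12\bigl(\rho_{\mathbf u}(\mathbf a,\mathbf a)+\rho_{\mathbf u}(\mathbf b,\mathbf b)\bigr)
\]
over the nonzero entries and over $\mathbf u$ gives \eqref{eq:sparse}.
\end{proof}

\section{Main estimates}\label{sec:estimates}

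Let $\cU=\cU(g)$ be the group generated by the automorphisms $\alpha^w_t$, where $w$ is local, self-adjoint and fixed by the group $\alpha^g$. Any real local function is an allowed choice of $w$. The elements of $\cU$ preserve $\cA_\infty$ and commute with translations. They also commute with $\alpha^g$, by Lemma \ref{lem:dynamics}(a) with $V=\alpha^g_s$.

\subsection{Dephasing}

\begin{definition}
Let $\Phi$ be a finite composition of elements of $\cU$ and copies of $E$. We say that $\Phi$ is \emph{attainable} if for every finite $F\subset\cA$ and every $\eta>0$ there is $U\in\cU$ such that
\begin{equation}\label{eq:attain}
\|EUA-E\Phi A\|\le\eta,\qquad
|\Omega(UA\otimes UB)-\Omega(\Phi A\otimes\Phi B)|\le\eta
\end{equation}
for all $A,B\in F$ and all sparse $\Omega$.
\end{definition}

All the maps involved are linear contractions, so it is enough to consider the case where $F$ is the set of matrix units of a box. The identity is attainable, and if $\Phi$ is attainable then so is $\Phi\circ U$ for each $U\in\cU$.

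Call a probability measure on $X$ \emph{diffuse} if it has no atoms and the set $\{\sigma:T_v\sigma=\sigma\}$ is null for every $v\ne0$. Mixtures of diffuse measures are diffuse.

\begin{lemma}\label{lem:dephase}
Suppose that $\Phi$ is attainable and that, for every $\sigma\in X$, the measure $\mu_\sigma$ defined by $\mu_\sigma(f)=\omega_\sigma(\Phi f)$ is diffuse. Then $\Phi\circ E$ is attainable.
\end{lemma}

\begin{proof}
Fix a box $\Lambda$ and $\eta>0$. For a local function $f$ and a nonzero $c\in\{-1,0,1\}^\Lambda$ put
\[
f^c=\sum_{x\in\Lambda}c_x\tau_xf .
\]

\noindent\textbf{Step 1.} We find a real local function $f$ and $v>0$ such that, for all $c$ and $\sigma$, we have $\|f^c\|\le1/2$ and the variance of $f^c$ under $\mu_\sigma$ is at least $v$.

First fix $c$ and $\sigma$, and choose $x_0$ with $c_{x_0}\ne0$. As $\mu_\sigma$ is diffuse, its support contains a configuration $\xi$ with no nonzero period and a configuration $\xi'$ outside the orbit of $\xi$. Among the points $T_x\xi$ and $T_x\xi'$, $x\in\Lambda$, the point $T_{x_0}\xi$ appears only once. Let $f$ be the indicator of a cylinder that separates it from the others. Then $f^c(\xi)=c_{x_0}$ and $f^c(\xi')=0$, so $f^c$ has positive variance.

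The variance is continuous in $\sigma$. By compactness there are indicators $f_1,\dots,f_m$ such that, for each $c$ and $\sigma$, some $f_i^c$ has positive variance. Put $f=\sum_iM^if_i$ with an integer $M>2|\Lambda|$. The value of $f^c$ determines the values of all the $f_i^c$, so $f^c$ always has positive variance. Rescaling $f$ and using compactness again completes this step.

\smallskip
\noindent\textbf{Step 2.} Choose $U\in\cU$ so that \eqref{eq:attain} holds for the matrix units of $\Lambda$, and so that the variance of each $f^c$ in each state $\omega_\sigma\circ U$ is at least $v/2$. The second property is obtained by adding the functions $f^c$ and $(f^c)^2$ to $F$ and increasing the accuracy.

If $Z,Z'$ are independent copies of a real variable bounded by $1/2$, then $|\mathbb E e^{iZ}|^2=\mathbb E\cos(Z-Z')\le1-\frac23\operatorname{Var}Z$. So the unitaries $z=\exp(if^c)$ satisfy
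\[
\|Uz-1\|\le1/2,\qquad\sup_\sigma|\omega_\sigma(Uz)|\le\sqrt{1-v/3}.
\]
The first bound controls the off-diagonal entries of the matrix $\pi_J(Uz)\in\cA_{B_J}$. The second controls its diagonal entries, up to an error that tends to $0$ as $J\to\infty$. Hence there is $\vartheta<1$ such that, for all large $J$,
\begin{equation}\label{eq:entries}
\text{every entry of }\pi_J(Uz)\text{ has modulus at most }\vartheta .
\end{equation}

\smallskip
\noindent\textbf{Step 3.} For large $J$ let $y=(3J,0,\dots,0)$ and define
\[
w=\sum_{j=1}^J\sigma_0\cdot\tau_{jy}f,\qquad U_J=U\circ\alpha^w_1\in\cU,
\]
where $\sigma_0$ is the coordinate function at the origin. Diagonal observables are fixed by $\alpha_1^w$ and by $E$. So \eqref{eq:attain} holds for $U_J$ and $\Phi\circ E$ when $A$ and $B$ are diagonal matrix units of $\Lambda$. Since $E$ kills the other matrix units, it remains to prove that, as $J\to\infty$,
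\begin{equation}\label{eq:offdiag}
\|EU_JA\|\to0,\qquad\sup_{\Omega\text{ sparse}}|\Omega(U_JA\otimes U_JB)|\to0,
\end{equation}
when $A$ is an off-diagonal matrix unit of $\Lambda$ and $B$ is any matrix unit of $\Lambda$. The case where the two factors are exchanged is identical.

Let $\Lambda'\supset\Lambda$ be a box containing the supports of all translates of $f$ whose support meets $\Lambda$. By splitting $A$ and $B$ into a fixed number of terms, we may assume that they are matrix units of $\Lambda'$ whose two patterns agree off $\Lambda$. Write $A=e_{ab}$ and $c=(a-b)|_\Lambda$.

We compute the change in $\sum_x\sum_j\sigma_x\,\tau_{x+jy}f$ when $b$ is replaced by $a$. For large $J$, at most one factor of each term is affected. The terms in which the first factor changes contribute $\sum_j\tau_{jy}f^c$. Those in which the second factor changes contribute $\sum_j\tau_{-jy}f'$, where
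\[
f'=\sum_x\bigl((\tau_xf)(a)-(\tau_xf)(b)\bigr)\sigma_x
\]
and the sum runs over the translates whose support meets $\Lambda$. Put $z=e^{if^c}$ and $z'=e^{if'}$. These local unitaries do not depend on $J$, and
\[
U_JA=UA\cdot\prod_{j=1}^J\tau_{jy}(Uz)\,\tau_{-jy}(Uz').
\]
The observables $UA$, $Uz$ and $Uz'$ lie in $\cA_\infty$. Replacing each by its image under $\pi_J$ therefore changes the product by $O(Je^{-J})$. The resulting operator $A_J$ is a tensor product of contractions on the disjoint boxes $B_J+jy$, $|j|\le J$. Their union $S$ has $(2J+1)^{d+1}$ sites. By \eqref{eq:entries}, all entries of $A_J\in\cA_S$ have modulus at most $\vartheta^J$.

In the same way, $U_JB$ is within $O(Je^{-J})$ of a contraction $B_J\in\cA_S$. Now $\|EA_J\|\le\vartheta^J$, and \eqref{eq:sparse} gives
\[
|\Omega(A_J\otimes B_J)|\le36(2J+1)^{4(d+1)}\vartheta^J .
\]
This proves \eqref{eq:offdiag}.
\end{proof}

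\subsection{Block dynamics}
For a box $B$ let $[\sigma]_B$ be the set of $\sigma'\sim\sigma$ that agree with $\sigma$ off $B$, and let $\Pi_Bf(\sigma)$ be the average of $f$ over $[\sigma]_B$. Define
\[
L_n=\frac1{|B_n|}\sum_x(\Pi_{B_n+x}-1).
\]
This is a generator of the kind considered in \S\ref{ss:markov}. Its jump rates
\[
r(\sigma,\sigma')=\frac1{|B_n|}\sum_{x:\ \sigma'\in[\sigma]_{B_n+x}}\frac1{\#[\sigma]_{B_n+x}},\qquad\sigma'\neq\sigma,
\]
are symmetric in $\sigma,\sigma'$ and translation invariant.

\begin{lemma}\label{lem:block}
Let $(a,b)$ be a move and $f=e_{aa}-e_{bb}$. Then $\limsup_{n\to\infty}\|e^{TL_n}f\|\le e^{-T}$ for every $T>0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the domain of $a$ and $b$, and call a function $u$ odd if $u\circ\theta_{ab}=-u$. Then $f$ is odd. Split $L_n=L_{\rm in}+L_{\rm out}+L_{\rm edge}$ according to whether the block contains $\Lambda$, lies at distance greater than $2R$ from $\Lambda$, or does neither. The operators $L_{\rm in}$ and $L_{\rm edge}$ are bounded, and $\|L_{\rm edge}\|=O(1/n)$.

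If $B\supset\Lambda$, then $\theta_{ab}$ permutes each set $[\sigma]_B$, so $\Pi_B$ kills odd functions. Thus $L_{\rm in}$ acts on odd functions as multiplication by $-\lambda_n$, where $\lambda_n\to1$. The semigroup $e^{tL_{\rm out}}$ commutes with composition by $\theta_{ab}$, since its jumps neither depend on nor change the sites in $\Lambda$. Hence $u_t=e^{-\lambda_nt}e^{tL_{\rm out}}f$ is odd and solves $\dot u_t=L_nu_t-L_{\rm edge}u_t$. Duhamel's formula gives $\|e^{TL_n}f\|\le e^{-\lambda_nT}+T\|L_{\rm edge}\|$.
\end{proof}

\begin{lemma}\label{lem:quantize}
Let $n\ge n_0$. There is a local self-adjoint $w$, fixed by $\alpha^g$, such that the Markov operators $P_t=E\circ\alpha^w_t$ on $C(X)$ have the following properties.

(a) For every local function $f$ we have $P_tf=f+t^2L_nf+O(t^3)$ in norm.

(b) For all sufficiently small $t>0$, the measures $f\mapsto P_tf(\sigma)$, $\sigma\in X$, are all diffuse.
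\end{lemma}

\begin{proof}
Suppose that the lexicographically first site where $\sigma$ and $\sigma'$ differ is the origin. Then $r(\sigma,\sigma')$ vanishes unless they agree off $B_{2n}$, and in that case it depends only on their restrictions $a,b$ to $B_{2n+2R}$. Put $w=\sum\sqrt{r(a,b)}\,e_{ab}$, summed over these pairs. Every pair with $r(a,b)>0$ is a move, so $w$ is fixed by $\alpha^g$. The formal sum $W=\sum_x\tau_xw$ has zero diagonal and off-diagonal entries $\sqrt{r(\sigma,\sigma')}$. For a local function $f$ we get $E[W,f]=0$ and
\[
-\tfrac12E[W,[W,f]](\sigma)=\sum_{\sigma'}r(\sigma,\sigma')\bigl(f(\sigma')-f(\sigma)\bigr)=L_nf(\sigma).
\]
Taylor's formula now gives (a).

Let $f$ be the indicator of the cylinder $[\sigma|_{B_n}]$. Each block contributes a nonpositive term to $L_nf(\sigma)$, and $\Pi_{B_n}f(\sigma)\le1/2$ by Lemma \ref{lem:compensate}(b). So $L_nf(\sigma)\le-1/(2|B_n|)$. There are finitely many such $f$. By (a), for each small $t>0$ there is $p\in(0,1/2)$ such that $1/2\le P_tf(\sigma)\le1-p$ for all $\sigma$. Consequently, each of the measures in (b) gives probability at most $1-p$ to every pattern on every translate of $B_n$.

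The state $\omega_\sigma$ is a product state, and $\alpha^w_t$ maps local observables to norm limits of local observables. Therefore the patterns on any fixed number of translates of $B_n$ become independent in the limit as their mutual distances grow. It follows that an atom has mass at most $(1-p)^m$ for every $m$. A configuration with period $v\ne0$ shows the same pattern on the boxes $B_n+j\ell v$, $0\le j\le m$. Letting $\ell\to\infty$, we see that this event also has probability at most $(1-p)^m$. This proves (b).
\end{proof}

\subsection{Thermalization in finite time}
By a \emph{test} we mean either an off-diagonal matrix unit, or a difference $e_{aa}-e_{bb}$ where $(a,b)$ is a move. A state vanishes on all tests if and only if it belongs to $\cM(g)$.

\begin{lemma}\label{lem:scramble}
Given tests $A_1,\dots,A_m$ and $\eta>0$, there is $U\in\cU$ such that $|\Omega(UA_i\otimes UA_i^*)|<\eta$ for all $i$ and all sparse $\Omega$.
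\end{lemma}

\begin{proof}
Using Lemma \ref{lem:block}, choose first $T$ and then $n\ge n_0$ so that $\|e^{TL_n}A_i\|^2<\eta/2$ for the diagonal tests. Take $w$ and $P_t$ from Lemma \ref{lem:quantize}, and put $t=\sqrt{T/N}$. By Chernoff's formula we can fix $N$ so large that $\|P_t^NA_i\|^2<\eta/2$ for these tests and Lemma \ref{lem:quantize}(b) applies.

We claim that $\Phi_j=(\alpha^w_t\circ E)^j$ is attainable for all $j\ge0$. If $\Phi_j$ is attainable, then so is $\Phi_j\circ\alpha_t^w$. For $f\in C(X)$ we have $\omega_\sigma(\Phi_j\alpha^w_tf)=P_t^{j+1}f(\sigma)$, and this measure is a mixture of diffuse measures. Lemma \ref{lem:dephase} shows that $\Phi_{j+1}$ is attainable.

The map $\Phi_{N+1}$ kills the off-diagonal tests and sends a diagonal test $A_i$ to $\alpha^w_t(P_t^NA_i)$. So $\|\Phi_{N+1}A_i\|^2<\eta/2$ for all $i$, and the lemma follows from \eqref{eq:attain}.
\end{proof}

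\begin{proposition}\label{prop:step}
Let $\cN$ be an open neighborhood of $\cM(g)$ in the state space of $\cA$, and let $\eta>0$. There are $U\in\cU(g)$, a flexible potential $k$ of radius at least $R$, and $\eps_0>0$ with the following property. For each $\eps\in(0,\eps_0)$ there is $T>0$ such that, for every state $\omega$,
\[
\operatorname{Leb}\{t\in[0,T]:\ \omega\circ\alpha_t^{g+\eps k}\circ U\notin\cN\}\le\eta T .
\]
\end{proposition}

\begin{proof}
By compactness there are tests $A_1,\dots,A_m$ and $c>0$ such that $\sum_i|\omega(A_i)|^2\ge c$ for all states $\omega\notin\cN$. Lemma \ref{lem:scramble} gives $U$ such that $Z=\sum_iUA_i\otimes UA_i^*$ satisfies $|\Omega(Z)|<c\eta$ for all sparse $\Omega$. By compactness, the same inequality holds for all $n$-sparse states, for some $n\ge R$. Take $k$ and $\eps_0$ from Lemma \ref{lem:sparse}.

Fix $\eps\in(0,\eps_0)$ and suppose that, for every $T$, some state $\omega_T$ violates the conclusion. Then the states
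\[
\Omega_T=\frac1T\int_0^T(\omega_T\circ\alpha_t^{g+\eps k})\otimes(\omega_T\circ\alpha_t^{g+\eps k})\,dt
\]
satisfy $\Omega_T(Z)\ge c\eta$. Any limit point of $\Omega_T$ as $T\to\infty$ is invariant, and hence $n$-sparse. This is a contradiction.
\end{proof}

\section{Construction of the Hamiltonian}

For a nonempty set $F$ of states put
\[
\Theta(h,T,F)=\sup_\omega\frac1T\int_0^T\dist(\omega\circ\alpha^h_t,F)\,dt .
\]
By Lemma \ref{lem:dynamics}(c) this is continuous in $h\in\cH$ for fixed $T$ and $F$. Cutting a long time interval into pieces of length $T$ gives
\begin{equation}\label{eq:subadd}
\limsup_{T'\to\infty}\Theta(h,T',F)\le\Theta(h,T,F).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:chain}]
Fix a complete metric on $\cH$. We construct flexible potentials $g_j$, automorphisms $V_j$ as in Lemma \ref{lem:dynamics}(a), and energy densities $h_j\in\cH$ such that
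\begin{equation}\label{eq:conj}
\alpha^{h_j}_t=V_j\alpha_t^{g_j}V_j^{-1}.
\end{equation}
We also construct nested closed neighborhoods $\cO_j$ of $h_j$ whose diameters tend to $0$. To begin, let $h_0=g_0$ be any flexible potential and let $V_0$ be the identity. Choose $\cO_0$ so small that $\delta_h\ne0$ for all $h\in\cO_0$.

\smallskip
\noindent\textbf{Step 1.} Suppose that stage $j$ has been built. The compact set
\[
\cM_j=\{\omega:\ \omega\circ V_j\in\cM(g_j)\}
\]
is contained in $\cG(h_j)$, by \eqref{eq:conj} and Proposition \ref{prop:ensembles}(a). Choose $0<\eta_j\le2^{-j}$.

When $d=1$ we make two further choices. By Proposition \ref{prop:ensembles}(b), $\cM_j$ meets $K_{+\infty}(h_j)$ in at most one point. We take $\eta_j$ so small that the states within distance $\eta_j$ of both these sets form a set of diameter at most $2^{-j}$. Using (K1), we then shrink $\cO_j$ so that $K_{+\infty}(h)$ lies within distance $\eta_j$ of $K_{+\infty}(h_j)$ for all $h\in\cO_j$. We arrange the same for $K_{-\infty}$.

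\smallskip
\noindent\textbf{Step 2.} Apply Proposition \ref{prop:step} to $g_j$ with $\eta=\eta_j/4$ and
\[
\cN=\{\omega\circ V_j:\ \dist(\omega,\cM_j)<\eta_j/4\}.
\]
With the resulting $U$ and $k$, and a rational $\eps\in(0,\eps_0)$, set
\[
g_{j+1}=g_j+\eps k,\qquad V_{j+1}=V_jU^{-1},\qquad h_{j+1}=h_j+\eps V_{j+1}(k).
\]
As $V_{j+1}(k)\in\cH$ does not depend on $\eps$, we can take $\eps$ so small that $h_{j+1}$ is an interior point of $\cO_j$. The potential $g_{j+1}$ is flexible.

Since $U$ commutes with $\alpha^{g_j}$, conjugation by $V_{j+1}$ takes $\alpha^{g_j}$ to $\alpha^{h_j}$. It takes $\alpha^{\eps k}$ to $\alpha^{\eps V_{j+1}(k)}$ by Lemma \ref{lem:dynamics}(a). Classical evolutions commute, so Lemma \ref{lem:dynamics}(b) gives \eqref{eq:conj} at stage $j+1$.

For every state $\omega$ we now have
\[
\omega\circ\alpha_t^{h_{j+1}}\circ V_j=(\omega\circ V_{j+1})\circ\alpha_t^{g_{j+1}}\circ U .
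\]
As $\dist\le2$, Proposition \ref{prop:step} provides $T_j$ with $\Theta(h_{j+1},T_j,\cM_j)\le3\eta_j/4$. Choose a closed neighborhood $\cO_{j+1}\subset\cO_j$ of $h_{j+1}$, of diameter at most $2^{-j}$, such that
\begin{equation}\label{eq:persist}
\Theta(h,T_j,\cM_j)<\eta_j\qquad\text{for all }h\in\cO_{j+1}.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} The sequence $h_j$ converges to the point $h\in\bigcap_j\cO_j$. By \eqref{eq:subadd} and \eqref{eq:persist},
\[
\limsup_{T\to\infty}\Theta(h,T,\cG(h))\le\eta_j+\sup_{\omega\in\cG(h_j)}\dist(\omega,\cG(h))
\]
for every $j$. The right side tends to $0$ by \eqref{eq:usc}. This proves Theorem \ref{thm:main}.

Let $d=1$. A ground state of $h$ is stationary, so by \eqref{eq:persist} it lies within $\eta_j$ of $\cM_j$. It also lies within $\eta_j$ of $K_{+\infty}(h_j)$. By Step 1, $K_{+\infty}(h)$ has diameter at most $2^{-j}$ for all $j$, and so it is a single point. The same holds for $K_{-\infty}(h)$, and (K2) covers real $\beta$. The continuity of $\beta\mapsto\omega_\beta$ follows from (K1). Finally, the closed convex hull of this compact curve consists of the barycenters of the probability measures on it. This proves Theorem \ref{thm:chain}.
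\end{proof}

\section{Back to the introduction}

It remains to derive the three corollaries.

\begin{proof}[Proof of Corollary \ref{cor:stationary}]
If $\omega\circ\alpha^h_{t_0}=\omega$ for some $t_0>0$, then the integrand in \eqref{eq:main} is continuous, periodic and nonnegative, with mean zero. So it vanishes at $t=0$, and $\omega\in\cG(h)$. Conversely, all elements of $\cG(h)$ are stationary. Limit points of time averages are stationary as well, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
Suppose that there are counterexamples $\omega_r$, with volumes $\Lambda_r$, for a sequence $r\to\infty$. Let $\omega$ be a limit point, so that $\dist(\omega,\cG(h))\ge\eta$. For local $A$ and large $r$, the boundary term commutes with $A$, and hence $\omega_r([H_{\Lambda_r},A])=0$. Since $i[H_{\Lambda_r},A]\to\delta_h(A)$ in norm, $\omega(\delta_h(A))=0$. The local observables are a core, so $\omega$ is stationary. This contradicts Corollary \ref{cor:stationary}.
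\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:return}]
We use standard properties of KMS states at real $\beta$ from \cite[Sections 2.6 and 5.3]{BR}. Their GNS vectors are separating, and they are faithful because $\cA$ is simple. The extreme state $\omega$ is a factor state, so $(\psi-\omega)(\tau_xA)\to0$ as $x\to\infty$ for every $\omega$-normal state $\psi$ and every $A\in\cA$.

The GNS vector of $\omega$ is cyclic for the commutant, so the states dominated by a multiple of $\omega$ are norm dense among the normal states. We may thus assume that $\varphi$ lies in the compact $\alpha^h$-invariant set $F$ of states $\psi\le C\omega$. By Theorem \ref{thm:main} and compactness, it is enough to show that $F\cap\cG(h)=\{\omega\}$.

Let $\psi\in F\cap\cG(h)$. By (K1), $\psi$ is the barycenter of a probability measure on the compact set of pairs $(\beta',\psi')$ with $\psi'\in K_{\beta'}(h)$. Suppose that the event $\beta'\ge\beta+\eps$ has positive mass for some $\eps>0$, and let $\psi_1$ be the barycenter conditioned on this event. Then $\psi_1$ is dominated by a multiple of $\omega$, so it is $\omega$-normal.

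Since $\alpha^h$ is nontrivial, its spectrum contains a positive number. We can therefore choose $A\ne0$ whose $\alpha^h$-spectrum lies in a compact interval $I\subset(0,\infty)$ so short that
\[
c_1:=\max_{p\in I}e^{-(\beta+\eps)p}<\min_{p\in I}e^{-\beta p}=:c_2 .
\]
The KMS condition gives $\psi'(AA^*)\le c_1\psi'(A^*A)$ for all $\psi'\in K_{\beta'}(h)$ with $\beta+\eps\le\beta'\le\infty$. So this inequality holds for every translate of $\psi_1$. Let $\omega'\in K_\beta(h)$ be a limit point of $\omega\circ\tau_x$ as $x\to\infty$. It is also a limit of translates of $\psi_1$, and therefore
\[
c_2\,\omega'(A^*A)\le\omega'(AA^*)\le c_1\,\omega'(A^*A).
\]
This contradicts the faithfulness of $\omega'$. The event $\beta'\le\beta-\eps$ is excluded in the same way, after reversing time. Hence $\psi\in K_\beta(h)$. As $\psi\le C\omega$ and $\omega$ is extreme, $\psi=\omega$.
\end{proof}

\end{document}
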